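\documentclass[11pt, a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\p}{{\bf p}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\medskip\centerline{\bf Proof:}\medskip}

\begin{document}

\title{Linearly degenerate wave equations:\\ global solutions for large Cauchy data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Linearly degenerate wave equations $\sum f_{ij}(u_{x^1},u_{x^2},u_{x^3})u_{x^ix^j}=0$ correspond to quadratic line complexes, and the integrable ones have five nonlinear normal forms. For each of the five we prove that any smooth Cauchy data on a spacelike surface, trivial outside a compact set, extend to a unique smooth solution on the whole of $\R^3$. No smallness or symmetry is assumed. The solution decays like $|x|^{-1/2}$, and its radiation field is expressed through conformal maps onto slit domains. We also prove a converse. A quasilinear wave equation with bounded propagation speed has a bounded domain of states in which all smooth data evolve globally if and only if the domain is a tetrahedron and the equation comes from a tetrahedral complex of that tetrahedron.
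\end{abstract}

\section{Introduction}

The subject of this paper is the Cauchy problem for quasilinear wave equations in three independent variables,
\begin{equation}
\sum_{i,j} f_{ij}(\p)\,u_{ij}=0, \qquad \p=(u_1,u_2,u_3),
\label{u}
\end{equation}
where subscripts of $u$ denote partial derivatives. Solutions and data are real and $C^\infty$. Ferapontov and Moss \cite{FM} showed that (\ref{u}) is linearly degenerate exactly when the cones $f_{ij}dp^idp^j=0$ are formed by the lines of a quadratic complex in $P^3$. They reduced the nonlinear integrable equations of this class, over $\mathbb C$, to five normal forms:
\begin{align}
&(b_3-b_2)u_1u_{23}+(b_1-b_3)u_2u_{13}+(b_2-b_1)u_3u_{12}=0, \tag{I}\\
&u_{11}+u_1u_{23}-u_2u_{13}=0, \tag{II}\\
&u_{12}+u_2u_{13}-u_1u_{23}=0, \tag{III}\\
&u_{22}+u_{13}+u_2u_{33}-u_3u_{23}=0, \tag{IV}\\
&u_{13}+u_1u_{22}-u_2u_{12}=0. \tag{V}
\end{align}
We take the $b_i$ real and distinct. Equation (I) corresponds to the tetrahedral complex and governs Veronese webs \cite{Za}, and (IV) is Pavlov's equation. In all five cases $f$ is Lorentzian wherever $\det f\neq0$.

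Interest in linear degeneracy comes largely from the expectation that smooth solutions do not break down. Majda's conjecture \cite{Ma} is a conditional form of it, which concerns solutions that stay in a compact part of the domain of hyperbolicity. Global existence in $2+1$ dimensions is known for small data \cite{Al}, and for special large data such as short pulses \cite{DXY} and perturbations of travelling waves \cite{LZ}. It fails for large data in general, for instance for timelike minimal surfaces \cite{Wo}.

In the integrable case, Zakharevich \cite{Za} related (I) to a nonlinear Riemann problem, and Manakov and Santini \cite{MS} developed an inverse scattering transform for vector fields. For (IV) with data on a characteristic plane, this transform was made rigorous globally for small data by Grinevich, Santini and Wu \cite{GSW}, and locally in time for large data by Wu \cite{Wu}. Special global solutions and numerical evidence of regularity were given in \cite{FKK}.

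Our first result has no restriction on the size of the data. Let $\Sigma\subset\R^3$ be the image of an embedding of $\R^2$ which is affine outside a compact set. Cauchy data on $\Sigma$ will be called {\it admissible} if $\det f\ne0$ along $\Sigma$, the surface $\Sigma$ is spacelike, and outside a compact set the data are those of an affine function $u^0$.

\begin{theorem}
For each of the equations {\rm (I)--(V)}, any admissible Cauchy data extend to a unique smooth solution $u$ on $\R^3$. It satisfies $\det f\neq0$ everywhere, every inextendible causal curve meets $\Sigma$ exactly once, and
\begin{equation}
|u-u^0|+|\partial u-\partial u^0|\leq C(1+|x|)^{-1/2}.
\label{decay}
\end{equation}
\end{theorem}

For example, for (IV) and the plane $x^1=x^3$, compactly supported data are admissible as soon as $u_2<1$. We know of no earlier global existence theorem for unrestricted large data for a quasilinear wave equation in more than one space dimension.

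The rate in (\ref{decay}) is that of the linear wave equation. Theorem 2 of Sect.~4.3 shows that $|x|^{1/2}(u-u^0)$ has a limit along every light ray of $u^0$, and computes this limit.

In Sect.~5 we start from an arbitrary equation (\ref{u}) with bounded propagation speed. We ask for which domains $\Omega$ of values of $\p$ all smooth data in $\Omega$, with no condition at infinity, give global solutions staying in $\Omega$. Theorem 3 says that for bounded $\Omega$ this property characterises the tetrahedral complex. Thus global solvability forces both linear degeneracy and integrability. A concrete instance is the following statement.

\medskip

\noindent{\it Any smooth data at $t=0$ with $|u_x|<1-u_t$ and $|u_y|<1+u_t$ generate a global smooth solution, satisfying the same inequalities, of the equation}
\begin{equation}
\begin{array}{c}
(4-u_x^2-u_y^2)u_{tt}+2(1+u_t)u_xu_{tx}-2(1-u_t)u_yu_{ty}\\[1mm]
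=\big((1+u_t)^2-u_y^2\big)u_{xx}+2u_xu_yu_{xy}+\big((1-u_t)^2-u_x^2\big)u_{yy}.
\end{array}
\label{ex}
\end{equation}

The proof of Theorem 1 turns the data into a loop of plane curves (Sect.~3), and recovers space-time as a family of holomorphic discs with boundaries on these curves (Sect.~4). The nonlinear Riemann problem goes back to \cite{Za, MS}. The use of a Beltrami equation, and of a Riemann problem with a shift, is borrowed from \cite{GSW}. Continuation of discs by index and compactness arguments is the method of \cite{Sh, Fo}, and LeBrun and Mason \cite{LM} used discs to construct global Einstein--Weyl spaces. What is new here is that both steps are carried out for all admissible data, together with the uniform estimate of Lemma 4. That estimate prevents the loss of hyperbolicity and also gives the decay.

\section{Integrable equations and their Cauchy data}

In this section we bring (I)--(V) to a common form (Sect.~2.1), rewrite the Cauchy data (Sect.~2.2), and collect the analytic tools (Sect.~2.3).

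\subsection{A common form of the five equations}

The Lax pairs listed in \cite{FM} are annihilated by the following $1$-forms:
\begin{align*}
\text{(I)}\quad&\omega=\textstyle\sum_i u_i\prod_{j\neq i}(\lambda-b_j)\,dx^i,\\
\text{(II)}\quad&\omega=dx^3+\lambda(u_1dx^1+u_2dx^2)-\lambda^2u_1dx^2,\\
\text{(III)}\quad&\omega=(\lambda-1)u_1dx^1+\lambda u_2dx^2+\lambda(\lambda-1)dx^3,\\
\text{(IV)}\quad&\omega=(\lambda^2-\lambda u_3+u_2)dx^1+(\lambda-u_3)dx^2-dx^3,\\
\text{(V)}\quad&\omega=(\lambda^2-\lambda u_2)dx^3-\lambda dx^2-u_1dx^1.
\end{align*}
Where $\det f\ne0$, the covector $\omega(\lambda)$ runs over the null conic of $f$, and the equation is equivalent to $\omega\wedge d\omega=0$ for all $\lambda$. Put $\mu=1/\lambda$, and near $\mu=0$ replace $\omega$ by $\mu^2\omega$. Direct multiplication gives $\omega\equiv m\,dX$ for the following moduli, jets $X$ and factors $m$:
$$
\begin{array}{llll}
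 & \text{modulo} & X & m\\ \hline
\text{(I)} & \lambda-b_i & x^i & u_i\prod_{j\ne i}(b_i-b_j)\\
 & \mu & u & 1\\
\text{(II)} & \lambda^2 & x^3+\lambda u & 1-\lambda u_3\\
 & \mu^2 & x^2-\mu x^1 & -u_1+\mu u_2\\
\text{(III)} & \lambda & x^1 & -u_1\\
 & \lambda-1 & x^2 & u_2\\
 & \mu^2 & x^3+\mu u & 1-\mu-\mu u_3\\
\text{(IV)} & \mu^4 & x^1+\mu x^2-\mu^2x^3-\mu^3u & 1-\mu u_3+\mu^2u_2+\mu^3u_1\\
\text{(V)} & \lambda & x^1 & -u_1\\
 & \mu^3 & x^3-\mu x^2-\mu^2u & 1-\mu u_2+\mu^2u_3
\end{array}
$$
In each case the moduli define four real points, counted with multiplicity.

Set $\lambda=\tan(\theta/2)$ and multiply $\omega$ by $\cos^2(\theta/2)$. Then $\omega$ takes values in
$$
\T=\operatorname{span}(1,\cos\theta,\sin\theta).
$$
Let $D(\theta)$ be a real trigonometric polynomial of degree two whose zeros are the four points. Let $\A=C^\infty(S^1)/(D)$, a real algebra of dimension four, and write $[\phi]$ for the class of $\phi$. The column $X$ identifies the space of variables $(x,u)$ with $\A$. The $u$-axis becomes a one-dimensional ideal $\R{\bf e}$. The table says that $\omega=m\,dX$ in $\A$, where $m=m(\p)$ is never zero and is invertible exactly when $\det f\neq0$.

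\begin{lemma}
For every invertible $g\in\A$ one has $\A=g\T\oplus\R{\bf e}$. Graphs of solutions with $\det f\ne0$ are, locally, exactly the hypersurfaces in $\A$ on which
\begin{equation}
dX=g\,\omega,\qquad \omega(\theta)\wedge d\omega(\theta)=0\ \text{ for all }\theta,
\label{web}
\end{equation}
with $g$ invertible and $\omega$ a $\T$-valued $1$-form.
\end{lemma}

\pf

A nonzero element of $\T$ has at most two zeros. So $\T$ embeds in $\A$ and contains no nonzero ideal, which gives the first claim. Let $\ell$ be the functional with kernel $\T$ and $\ell({\bf e})=1$. Then the form $\ell(ab)$ is nondegenerate. The hyperplane $g\T$ is the kernel of $\ell(g^{-1}\,\cdot)$, and the hyperplane of slope $\p$ is the kernel of $\ell(m\,\cdot)$. They coincide exactly when $m$ is a real multiple of $g^{-1}$. The Frobenius condition is insensitive to this multiple.

\subsection{Cauchy data}

The map $\omega$ identifies each tangent space with $\T$. Causal vectors become functions of constant sign, and spacelike vectors become functions with two simple zeros.

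Translations, and multiplication of $X$ by a constant invertible element, preserve (\ref{web}) and the $u$-direction. We may therefore assume that the graph of $u^0$ is $\T$, and write $X=x+u{\bf e}$ with $x\in\T$. Admissible data then give smooth maps $X_0, g_0:\R^2\to\A$ with the following properties:

\smallskip
\noindent (a) $g_0$ is invertible, and $\omega_0=g_0^{-1}dX_0$ is $\T$-valued;

\noindent (b) for every tangent vector $v\neq0$, the function $\omega_0(v)$ has two simple real zeros;

\noindent (c) outside a compact set, $g_0=1$ and $X_0$ is a linear map $L:\R^2\to\T$.
\smallskip

\noindent The construction of the solution will use only (a)--(c).

Put $\zeta=\theta+i\epsilon$ and $z=e^{i\zeta}$. By (b), at each point of $\R^2$ the form $z\omega_0$ is a real linear isomorphism onto $\mathbb C$ for $|z|<1$. Also by (b), the forms $\omega_0(\theta)$ and $\partial_\theta\omega_0(\theta)$ are independent for real $\theta$.

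\subsection{Conjugate functions and the Beltrami equation}

For real $b$ on the circle let
$$
\tilde b(\theta)=\frac1{2\pi}\,{\rm p.v.}\!\int\cot\frac{\theta-\varphi}{2}\,b(\varphi)\,d\varphi,\qquad \C b=ib-\tilde b.
$$
The function $\C b$ extends holomorphically to $|z|<1$. The operator $\C$ is bounded on $L^q$ for $1<q<\infty$, and on the H\"older spaces $C^{j,\gamma}$. Let $\mathcal H$ consist of the functions $\phi$ on the circle for which $z\phi$ extends holomorphically to the disc. Its real elements form $\T$, so every $\phi\in\mathcal H$ can be written as
\begin{equation}
\phi=T+\C(\im\phi),\qquad T\in\T.
\label{split}
\end{equation}

\begin{lemma}
For smooth real $b$ the class $[\C(Db)]$ is real, and
$$
\big|[\C(Db)]\big|\leq C\|b\|_{L^1},\qquad \ell[\C(Db)]=c_0\int b\,d\theta,
$$
with a constant $c_0\neq0$.
\end{lemma}

\pf

Modulo $D$, the function $\C(Db)$ equals $-\frac1{2\pi}\int K(\theta,\varphi)b(\varphi)d\varphi$, where
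$$
K=\big(D(\varphi)-D(\theta)\big)\cot\frac{\theta-\varphi}2.
$$
This kernel is a trigonometric polynomial, which gives the bound. Computing it for $D=e^{in\theta}$, $|n|\le2$, shows that $K(\cdot,\varphi)-\tilde D\in\T$. Finally, $\ell[\tilde D]\ne0$. Otherwise $\tilde D-T$ would be a real multiple of $D$ for some $T\in\T$, which the top Fourier coefficient forbids.

\medskip

We use the following standard facts, see \cite{AB} and Chapters 4 and 5 of \cite{AIM}. The Beurling transform $S:\phi_{\bar w}\mapsto\phi_w$ has $L^q$ norm tending to $1$ as $q\to2$. For compactly supported $\nu$ with $|\nu|\leq k<1$, the equation $F_{\bar w}=\nu F_w$ has a unique $W^{1,2}_{loc}$ solution with $F-w\to0$ at infinity. This {\it principal solution} is a homeomorphism, and $F_{\bar w}=(1-\nu S)^{-1}\nu$. If the coefficients converge almost everywhere, with fixed $k$ and supports in a fixed compact set, the principal solutions converge uniformly. If $\nu$ is smooth in $w$ and in a parameter, then $F$ is a diffeomorphism, smooth in both.

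\begin{lemma}
Let $q>2$ and $k\|S\|_q<1$. Suppose that $w(\zeta)$ is of class $W^{1,q}$ in a disc $B$ and satisfies $|w_{\bar\zeta}|\leq k|w_\zeta|+C_0$. Then on any smaller disc the $W^{1,q}$ norm of $w$, and hence its $C^{1-2/q}$ norm, is at most $C(\|w\|_{L^q(B)}+C_0)$.
\end{lemma}

\pf

For a cut-off function $\chi$ we have
$$
\|(\chi w)_\zeta\|_q\leq\|S\|_q\|(\chi w)_{\bar\zeta}\|_q\leq k\|S\|_q\|(\chi w)_\zeta\|_q+C(\|w\|_{L^q(B)}+C_0),
$$
and the first term on the right can be absorbed.

\section{From Cauchy data to a loop of plane curves}

For real $\theta$ the form $\omega_0(\theta)$ defines a foliation of $\R^2$, and its holonomy will be converted into a curve by conformal welding (Sect.~3.1). For $|z|<1$ the same form defines a complex structure. This provides holomorphic discs with boundaries on the curves (Sect.~3.2).

\subsection{Holonomy and welding}

For $0<\epsilon\leq1$ write
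$$
\omega_0(\zeta)=\alpha+i\epsilon\beta,\qquad L(y)(\zeta)=\xi+i\epsilon\eta,\qquad y\in\R^2,
$$
with $\alpha,\beta,\xi,\eta$ real. These objects extend smoothly to $\epsilon=0$. For all $0\le\epsilon\le1$ the pair $(\alpha,\beta)$ is a coframe. It equals $(d\xi,d\eta)$ outside a square $|\xi|,|\eta|<R$, with $R$ independent of $\zeta$.

Define a vector field $V$ by $\alpha(V)=0$, $\beta(V)=1$. It has no zeros, and it equals $\partial_\eta$ outside the square. By the Poincar\'e--Bendixson theorem, a bounded half-orbit would produce a closed orbit, and hence a zero of $V$. So every orbit runs from $\eta=-\infty$ to $\eta=+\infty$ and crosses $\eta=-R$ once.

Let $\sigma$ be the value of $\xi$ at this crossing, and let $\tau+R$ be the time elapsed since then. Then $(\sigma,\tau)$ are global coordinates on $\R^2$, smooth in $\zeta$. By compactness there is $R'$ such that
\begin{equation}
(\xi,\eta)=\begin{cases}(\sigma,\tau)&\text{if }\tau\leq-R\text{ or }|\sigma|\geq R,\\ (h(\sigma),\tau+\kappa(\sigma))&\text{if }\tau\geq R'.\end{cases}
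\label{hol}
\end{equation}
Here $h$ is an increasing diffeomorphism of $\R$, and $h(\sigma)-\sigma$ and $\kappa$ vanish for $|\sigma|\geq R$. Moreover,
\begin{equation}
\omega_0(\zeta)=(A+i\epsilon B)\,d\sigma+i\epsilon\,d\tau,
\label{AB}
\end{equation}
where $A>0$, and $A$, $1/A$, $B$ are uniformly bounded.

For $\epsilon=0$ we write $\sigma(\theta,y)$ and $h_\theta$. We claim that
\begin{equation}
[\sigma(\cdot,y)]=X_0(y),\qquad h_\theta(\sigma)-\sigma\ \text{ is divisible by } D(\theta).
\label{jets}
\end{equation}
Indeed, choose a smooth representative $\hat X(\theta,y)$ of $X_0(y)$ which equals $L(y)(\theta)$ outside the compact set of (c). By (a), $V\hat X=D(\theta)\varrho(\theta,y)$ with $\varrho$ smooth and compactly supported. Integration along the orbits gives both statements.

\begin{proposition}
There are smooth families of diffeomorphisms $J_\theta$ and $F_\theta$ of $\mathbb C$ with the following properties.

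\noindent {\rm (1)} $J_\theta$ is the identity outside a compact set, and $J_\theta=h_\theta$ on $\R$.

\noindent {\rm (2)} $F_\theta$ is holomorphic in the lower half-plane, and $F_\theta\circ J_\theta^{-1}$ is holomorphic in the upper half-plane.

\noindent {\rm (3)} $F_\theta(w)=w+D(\theta)G(\theta,w)$, where $G$ is smooth, is holomorphic in $w$ outside a fixed compact set, and vanishes at $w=\infty$.
\end{proposition}

\pf

By (\ref{jets}), the isotopy $\sigma+t(h_\theta(\sigma)-\sigma)$, $0\leq t\leq1$, is generated by a vector field $D(\theta)v(t,\theta,\sigma)$. By Borel's lemma, $v$ has a smooth compactly supported extension to $w\in\mathbb C$ such that $v_{\bar w}$ vanishes to infinite order on $\R$. Let $J_\theta$ be the time-one map of the extended field $Dv$.

This map satisfies (1) and preserves both half-planes. Along the flow we have $\partial_tJ_{\bar w}=D(v_wJ_{\bar w}+v_{\bar w}\overline{J_w})$. Hence $J_{\bar w}$ is divisible by $D$ and vanishes to infinite order on $\R$.

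Put $\nu=J_{\bar w}/J_w$ in the upper half-plane and $\nu=0$ in the lower one. Then $\nu$ is smooth, compactly supported and divisible by $D(\theta)$. Its principal solution $F_\theta$ satisfies (2), and the formula $F_{\bar w}=(1-\nu S)^{-1}\nu$ gives (3). This finishes the proof.

\medskip

The curves attached to the Cauchy data are $\Gamma_\theta=F_\theta(\R)$.

\subsection{The discs of the initial surface}

\begin{proposition}
For every $y\in\R^2$ the function $\psi_y(\theta)=F_\theta(\sigma(\theta,y))$ belongs to $\mathcal H$.
\end{proposition}

\pf

We first construct the function inside the disc. Choose a linear complex coordinate $v$ on $\R^2$ so that
$$
z\omega_0=a\,(dv+\nu\,d\bar v),\qquad |\nu|<1\ \text{ for }|z|<1.
$$
The coefficients are holomorphic in $z$. Outside a compact set they take values $a_\infty,\nu_\infty$ independent of $v$.

We seek a solution of $d\psi\wedge\omega_0=0$ in the form $z\psi=zL+\phi$, with $\phi\to0$ at infinity. This is the equation
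$$
\phi_{\bar v}-\nu\phi_v=a_\infty(\nu-\nu_\infty).
$$
It is solved by the Cauchy transform of $(1-\nu S)^{-1}a_\infty(\nu-\nu_\infty)$. Locally uniformly in $z$, the Neumann series converges in $L^q\cap L^{q'}$ for some $q>2$, where $q'$ is the dual exponent. So $\phi$ is continuous, tends to zero at infinity, and is holomorphic in $z$. It remains to prove that $\psi(\zeta,y)\to\psi_y(\theta_0)$ as $\zeta\to\theta_0\in\R$.

For small $\epsilon>0$ use the coordinate $w=\sigma+i\epsilon\tau$ on $\R^2$. By (\ref{AB}), the Beltrami coefficient of $\psi$ in this coordinate is
$$
\frac{A-1+i\epsilon B}{A+1+i\epsilon B}.
$$
Its modulus is bounded by a constant less than $1$. By (\ref{hol}), as $\zeta\to\theta_0$ it tends to $0$ in the lower half-plane and to $(h_{\theta_0}'-1)/(h_{\theta_0}'+1)$ in the upper one. The convergence is locally uniform off the real axis.

To normalise at infinity, take a smooth function $0\le\rho\le1$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
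$$
H_\zeta(w)=w+\rho(\im w)\big(h(\sigma)-\sigma+i\epsilon\kappa(\sigma)\big).
$$
For small $\epsilon\geq0$ these maps are uniformly bi-Lipschitz diffeomorphisms, smooth in $\zeta$. By (\ref{hol}), $H_\zeta(w)=L(y)(\zeta)$ outside a fixed compact set of the $w$-plane. Thus $\psi\circ H_\zeta^{-1}$ is a principal solution. Its coefficient is supported in a fixed compact set, is bounded away from $1$ in modulus, and converges almost everywhere. Hence $\psi$ converges locally uniformly as a function of $w$.

By Proposition 1, the function
$$
\psi^*(w)=\begin{cases}F_{\theta_0}(w),&\im w\leq0,\\ F_{\theta_0}\circ J_{\theta_0}^{-1}\big(h_{\theta_0}(\sigma)+i\im w\big),&\im w\geq0,\end{cases}
$$
is Lipschitz, solves the limiting equation, and satisfies $\psi^*-H_{\theta_0}\to0$ at infinity. By uniqueness it is the limit. For fixed $y$ we have $w\to\sigma(\theta_0,y)$, so $\psi(\zeta,y)\to F_{\theta_0}(\sigma(\theta_0,y))$. This finishes the proof.

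\section{Holomorphic discs and global solutions}

\subsection{The space of discs}

Let $\M$ be the set of smooth $\psi\in\mathcal H$ such that $\psi(\theta)\in\Gamma_\theta$ for all $\theta$. Thus $\psi=F_\theta(\sigma(\theta))$ with $\sigma$ real. By Proposition 1(3) the class $[\psi]=[\sigma]$ is real, and we define
$$
X(\psi)=[\psi]=x+u{\bf e}.
$$
By (\ref{split}),
$$
\psi=T+\C(Db),\qquad T\in\T,\qquad b(\theta)=\im G(\theta,\sigma(\theta)).
$$

Write $F'_\theta=\partial_wF_\theta$. On $\R$ this is also the derivative along $\R$, because $F_{\bar w}=0$ there. The function $F'_\theta=1+DG_w$ has no zeros in $\mathbb C$ and tends to $1$ at infinity. It therefore has a smooth logarithm vanishing at infinity, and this logarithm is divisible by $D$. So we can put
$$
\arg F'_\theta(\sigma(\theta))=D\vartheta,\qquad g=\exp\C(D\vartheta).
$$
The function $g$ is holomorphic and nonvanishing in the disc, and $F'_\theta(\sigma)/g>0$ on the circle. With $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$ we have
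\begin{equation}
|G(\theta,\sigma)|+|\vartheta|\leq C\langle\sigma\rangle^{-1}.
\label{G}
\end{equation}
Here and below, constants do not depend on $\psi$.

\begin{lemma}
Put $I=\int\langle\sigma\rangle^{-1}d\theta$. For every $\psi\in\M$,
$$
u=c_0\int b\,d\theta,\qquad |x-T|+|u|+\big|\log[g]\big|+\|\sigma-T\|_{L^2}^2\leq CI\leq C'(1+|x|)^{-1/2}.
$$
Here $\log[g]$ stands for $[\C(D\vartheta)]$.
\end{lemma}

\pf

The formula for $u$, and the bounds on the first three terms, follow from Lemma 2 and (\ref{G}). The fourth term is bounded by (\ref{G}) and the $L^2$ boundedness of $\C$, since $\sigma-T=\C(Db)-DG$.

To estimate $I$, fix $N\geq1$. At points where $|T(\theta)|\leq N$ or $|\sigma-T|\leq|T(\theta)|/2$, we have $\langle\sigma\rangle^{-1}\leq C_N\langle T(\theta)\rangle^{-1}$. At all other points $|\sigma-T|>N/2$, so they form a set of measure at most $CN^{-2}I$. For $N$ large this term can be absorbed, and we obtain
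$$
I\leq C\int\langle T(\theta)\rangle^{-1}d\theta.
$$
For $T\in\T$, the set $\{|T(\theta)|\leq a\}$ has measure at most $C(a/\|T\|)^{1/2}$. Integrating in $a$ gives $I\leq C(1+\|T\|)^{-1/2}$. Since $|x-T|\leq C$, the lemma follows.

\begin{lemma}
$\M$ is a three-dimensional manifold with tangent spaces $g\T$. The map $x:\M\to\T$ is a diffeomorphism on each connected component.
\end{lemma}

\pf

{\it Regularity.} Let $\psi$ be a $C^1$ element of $\mathcal H$ with $\psi(\theta)\in\Gamma_\theta$. Differentiating $\psi=F_\theta(\sigma)$ gives $\im(\psi'/g)=\im(\partial_\theta F/g)$. Since $\psi'/g\in\mathcal H$, formula (\ref{split}) yields
\begin{equation}
\psi'/g=T_1+\C\big(\im(\partial_\theta F/g)\big),\qquad T_1\in\T.
\label{boot}
\end{equation}
The polynomial $T_1$ is controlled by the last term and by the first Taylor coefficients of $z\psi$ and $1/g$ at $z=0$. Hence a $C^{j,\gamma}$ bound on $\psi$ gives a $C^{j+1,\gamma}$ bound, for every $j\geq0$. In particular $\psi$ is smooth.

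{\it Local structure.} In $\mathcal H\cap C^{j,\gamma}$, $j\geq3$, the set $\M$ is the zero set of the smooth map $\psi\mapsto\im F_\theta^{-1}(\psi)$. The differential of this map at a point of $\M$ is
$$
\delta\psi\mapsto\im(\delta\psi/F_\theta'(\sigma)),
$$
which is a positive multiple of $\im(\delta\psi/g)$. By (\ref{split}) it is onto, with kernel $g\T$. So $\M$ is a manifold, and $dX$ maps its tangent space onto $[g]\T$. By Lemma 1, $x$ is a local diffeomorphism.

{\it Properness.} Let $x(\psi)$ range over a bounded set. Then $T$ is bounded by Lemma 4. As $b$ is bounded, $\psi=T+\C(Db)$ is bounded in $L^q$ on the strip $0\leq\epsilon\leq1$, $0\le\theta\le2\pi$, for every finite $q$. Put
$$
w(\zeta)=F_\theta^{-1}(\psi(\zeta)),\qquad \zeta=\theta+i\epsilon.
$$
The maps $F_\theta^{-1}$ have Beltrami coefficients bounded by some $k<1$. Their displacement and their $\theta$-derivative are bounded. Therefore
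\begin{equation}
|w_{\bar\zeta}|\leq k|w_\zeta|+C,\qquad |w-\psi|\leq C.
\label{qr}
\end{equation}
The function $w$ is real for $\epsilon=0$. So its extension by $w(\bar\zeta)=\overline{w(\zeta)}$ is Lipschitz and satisfies the same differential inequality. Lemma 3 bounds $\sigma=w|_{\epsilon=0}$ in a H\"older norm, and (\ref{boot}) then bounds $\psi$ in every $C^{j,\gamma}$. Thus $x$ is proper.

A proper local diffeomorphism is a covering, and $\T$ is simply connected. This finishes the proof.

\subsection{Proof of Theorem 1}

{\it Existence and decay.} By Proposition 2, $y\mapsto\psi_y$ is a smooth map from $\R^2$ to $\M$. Let $\M_0$ be the component containing its image. By Lemma 5, $X(\M_0)$ is the graph of a smooth function $u$ on the whole of $\T$.

The form $\omega=g^{-1}d\psi$ on $\M_0$ is $\T$-valued, and $dX=[g]\omega$. For each $\theta$,
\begin{equation}
\omega(\theta)=\frac{F'_\theta(\sigma)}{g}\,d\sigma(\theta)
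\label{exact}
\end{equation}
is a positive multiple of an exact form. By Lemma 1, $u$ is a solution with $\det f\neq0$. Its gradient is a smooth function of $\log[g]\in\A$ which vanishes at $0$. So Lemma 4 gives (\ref{decay}).

{\it The data are attained.} By (\ref{jets}), $X(\psi_y)=X_0(y)$. It remains to compare the tangent hyperplanes. By (\ref{AB}) and (\ref{exact}), at a given $y$ the pull-back of $\omega(\theta)$ equals $c(\theta)\omega_0(\theta)$ with $c>0$.

For a basis $v_1,v_2$ of $\R^2$, the quadratic polynomials $z\omega_0(v_1)$ and $z\omega_0(v_2)$ are coprime by (b). The identity $\omega(v_1)\omega_0(v_2)=\omega(v_2)\omega_0(v_1)$ then shows that $c$ is independent of $\theta$. Hence $c[g]\omega_0(v)=g_0\omega_0(v)$ for all $v$. Choosing $v$ so that $\omega_0(v)$ has no common zero with $D$, we get $c[g]=g_0$. Thus $[g]\T=g_0\T$.

{\it Causal structure.} Let $x(r)$ be a future-inextendible causal curve, so that $\omega(\dot x)\geq0$. By (\ref{exact}), each $\sigma(\theta)$ is nondecreasing along it. Also, the derivative of $\int\sigma\,d\theta$ is at least $c_K|\dot x|$ while the curve is in a compact set $K$.

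If the curve had an accumulation point, $\int\sigma\,d\theta$ would be bounded along it. The curve would then have finite length near that point and would end there. So $|x(r)|\to\infty$.

Along the curve $\sigma\geq-C$, and $\|\sigma-x\|_{L^2}\leq C$ by Lemma 4. Hence every limit of $x/|x|$ is a nonnegative element of $\T$. All such elements lie strictly on one side of the spacelike plane $L(\R^2)$. The same argument puts the past end of the curve on the other side, so the curve meets $\Sigma$. The surface $\Sigma$ is connected and spacelike, and it separates $\R^3$. So all future causal curves cross it in the same direction, and none can cross it twice.

{\it Uniqueness.} The difference between $u$ and another smooth solution satisfies a linear homogeneous wave equation with principal part $f_{ij}(\partial u)$. It has zero data on the Cauchy surface $\Sigma$, so it vanishes \cite{BGP}. This finishes the proof of Theorem 1.

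\subsection{The radiation field}

We keep the normalisation of Sect.~2.2. The future null directions of $u^0$ are $n=2-2\cos(\theta-\theta_0)$.

\begin{theorem}
Let $x_*\in\T$ and $s=x_*(\theta_0)$. The limit
$$
\mathcal F(\theta_0,s)=\lim_{r\to+\infty}r^{1/2}u(x_*+rn)
$$
exists and depends only on $\theta_0$ and $s$. If $D(\theta_0)\neq0$, it equals $-\pi c_0a/D(\theta_0)$. Here
\begin{equation}
\Psi(Z)=Z^2+s+a/Z+O(Z^{-2})
\label{Psi}
\end{equation}
is the unique conformal map of this form from the upper half-plane onto the complement of an arc $F_{\theta_0}([\sigma_0,\infty))$, $\sigma_0\in\R$.
\end{theorem}

\pf

Let $\psi$ be the disc over $x_*+rn$, and put $\zeta=\theta_0+r^{-1/2}Z$. By Lemma 4, $I\leq Cr^{-1/2}$, and $T\to Z^2+s$ locally uniformly. For $2\leq q<\infty$, the function $\psi-T=\C(Db)$ is bounded in $L^q(dZ)$ over a period of each horizontal line, since $r^{1/2}\int|b|^qd\theta\leq Cr^{1/2}I$.

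Apply Lemma 3 to (\ref{qr}) in the variable $Z$. Every sequence $r\to\infty$ then has a subsequence along which $\psi$ converges locally uniformly in the closed upper half-plane. The limit is $\Psi=Z^2+s+E$, with $E$ in the Hardy spaces $H^q$, $2\le q<\infty$.

The function $w=F_{\theta_0}^{-1}\circ\Psi$, extended by reflection, satisfies $|w_{\bar Z}|\leq k|w_Z|$, so it is quasiregular. The functions $\varrho^{-2}w(\varrho Z)$ tend to $Z^2$ in $L^q_{loc}$ as $\varrho\to\infty$, and hence locally uniformly by Lemma 3. Thus $w$ is a branched double covering of the plane which is real on $\R$. It therefore maps the upper half-plane homeomorphically onto some $\mathbb C\setminus[\sigma_0,\infty)$.

For large $Z$, $w$ is holomorphic with real Laurent coefficients, and $\Psi=w+O(1/w)$. Since $E\in H^2$, this gives (\ref{Psi}) with $a$ real.

Suppose $\Psi_0,\Psi_1$ are two such slit maps, with tips $\sigma_0\leq\sigma_1$ and constants $s_0,s_1$. Then
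\begin{equation}
\Psi_1^{-1}\circ\Psi_0=Z-\frac{s_1-s_0}{2Z}+\dots
\label{cap}
\end{equation}
maps the half-plane onto the complement of a slit of half-plane capacity $(s_1-s_0)/2$. A nonempty slit has positive capacity \cite{La}. So $s$ determines $\Psi$, and the whole family converges.

By Lemma 4, $r^{1/2}u=c_0\int b\,dZ$. For $N$ large and $N\leq|Z|\leq\pi r^{1/2}$ we have $T\geq cZ^2$. As $\sigma-T$ is bounded in $L^2(dZ)$, this region contributes $O(N^{-1})$, uniformly in $r$. Therefore
$$
\mathcal F(\theta_0,s)=c_0\int_\R\im G(\theta_0,w(Z))\,dZ.
$$
If $D(\theta_0)\neq0$, the integrand equals $\im E/D(\theta_0)$. Closing the contour in the upper half-plane gives $\int\im E\,dZ=-\pi a$. This finishes the proof.

\medskip

\noindent{\bf Remark.} By (\ref{cap}), $s$ is a capacity parameter. Loewner's equation \cite{La} then reads $\partial_s\Psi=\Psi_Z/(2(Z-W))$, where $W(s)$ is the preimage of the tip. Comparing the coefficients of $1/Z$ gives $\partial_sa=W$. Thus $\partial_s\mathcal F$ is proportional to the Loewner driving function of the curve $\Gamma_{\theta_0}$.

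\section{Global regularity and the tetrahedral complex}

Now let (\ref{u}) be arbitrary, with independent variables $t,x,y$. Suppose that $f$ is smooth, of signature $(+,-,-)$, on a connected open set $\Omega$ of values of $\p=(u_t,u_x,u_y)$. We assume that the propagation speed is bounded: for some $c>0$, all covectors $dt+c_1dx+c_2dy$ with $|c_1|,|c_2|\leq c$ are timelike throughout $\Omega$. Smooth solutions with values $\p\in\Omega$ are then locally determined by their data in cones of a fixed aperture.

We call $\Omega$ a {\it domain of global regularity} if all smooth data at $t=0$ with $\p\in\Omega$ extend to a smooth solution on $\R^3$ with $\p\in\Omega$. We call a plane {\it isotropic} for a complex if all its lines belong to the complex.

\begin{theorem}
{\rm (1)} If $\Omega$ is a domain of global regularity, then the equation is linearly degenerate. Moreover, $\Omega$ is a convex polyhedron with at most four faces, all lying in isotropic planes. If $\Omega=\R^3$, the equation is linear up to a factor.

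{\rm (2)} A bounded $\Omega$ is a domain of global regularity if and only if it is a tetrahedron and the equation is associated with a tetrahedral complex of this tetrahedron. In this case the equation is equivalent to {\rm (I)} under a real linear transformation.
\end{theorem}

\pf

Call the $u_t$-direction vertical. Let $\pi$ be a vertical plane, which after a rotation is $u_y={\rm const}$, and let $\Omega_\pi$ be a component of $\Omega\cap\pi$. By uniqueness, data with values in $\Omega_\pi$ which depend only on $x$ give solutions $u={\rm const}\cdot y+U(t,x)$. They satisfy
\begin{equation}
U_{tt}+(v_++v_-)U_{tx}+v_+v_-U_{xx}=0,
\label{1D}
\end{equation}
with bounded characteristic speeds $v_-<v_+$. Steps 1 and 2 use the classical theory of such $2\times2$ systems, see \cite{Se}.

\smallskip
{\it Step 1: linear degeneracy.} Along a characteristic of speed $v_\mp$, the point $\p$ moves in the null direction $(-v_\pm,1)$. Suppose $v_\pm$ were nonconstant along an integral curve of this direction. A simple wave with values on that curve would then break in finite time. So these curves are straight lines.

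Every null direction lies in a vertical plane. Hence the cubic form $\partial_kf_{ij}dp^idp^jdp^k$ vanishes on the null cone, that is,
$$
\partial_{(k}f_{ij)}=\varphi_{(k}f_{ij)}.
$$
This is the condition of linear degeneracy. It implies that $f$ is locally a nonvanishing multiple of the Monge form of a quadratic complex \cite{FM, AG}. The complex is determined by any open piece of it, so it is the same throughout $\Omega$. From now on $f$ denotes the Monge form. Then $\det f$ is a nonzero polynomial of degree at most four.

\smallskip
{\it Step 2: plane sections.} Let $l_\pm(\p)$ be the line of direction $(-v_\pm,1)$ through $\p\in\Omega_\pi$, and let $I_\pm$ be the set of all these lines. The line $l_\pm$ is constant along characteristics of speed $v_\mp$. Consequently the forms
$$
dm_\pm=\frac{dx-v_\pm dt}{v_+-v_-}
$$
are closed, and we can take $m_--m_+=t$.

Choose data equal to $\p$ at $x=0$ and to $\p'$ at $x=1$. The $v_+$-characteristic from $x=0$ and the $v_-$-characteristic from $x=1$ meet at the finite time $m_+(0,1)-m_+(0,0)$. At the meeting point the two lines are $l_-(\p)$ and $l_+(\p')$. Therefore
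$$
(l_-,l_+):\Omega_\pi\to I_-\times I_+
$$
is a homeomorphism. The sets $I_\pm$ are disjoint open arcs of the conic formed by the lines of the complex in $\pi$.

Each line of $I_\pm$ cuts $\Omega_\pi$ into two connected pieces, which lie on opposite sides of it. At each end of $I_\pm$ the lines tend to a line of the complex. As the speeds are bounded, this limit is either a non-vertical line or the line at infinity. Passing to the limit, $\Omega_\pi$ lies on one side of each finite limit line.

The set $\Omega_\pi$ is also closed in the intersection of these open half-planes. Indeed, along a sequence converging to a point of the intersection, $l_\pm$ cannot tend to an end of $I_\pm$. So $\Omega_\pi$ is a convex polygon, possibly unbounded, whose sides lie on non-vertical lines of the complex.

\smallskip
{\it Step 3: the faces.} Take a small horizontal disc $B\subset\Omega$. For $b\in B$ let $\phi(b)$ be the height of the upper end of the maximal vertical interval of $\Omega$ through $b$. By Step 2, either $\phi\equiv+\infty$, or $\phi$ is concave and piecewise affine on every chord of $B$. In the latter case $\phi$ is concave on $B$.

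Let $b$ be a point of differentiability, with tangent plane $\Pi$. The set on which the graph of $\phi$ touches $\Pi$ is convex, and it contains an open segment through $b$ in every direction. So it is a neighbourhood of $b$. By Step 2, an open set of lines of $\Pi$ belongs to the complex, and hence $\Pi$ is isotropic.

On an isotropic plane $\det f=0$. So there are at most four such planes, and none of them meets $\Omega$. By density and continuity, every finite upper end of a vertical interval lies on one of them. The same holds for lower ends.

Thus $\Omega$ lies in one cell $\Delta$ of the complement of the isotropic planes, and it is a union of full vertical chords of $\Delta$. Since $\Omega_\pi$ has no vertical side, $\Omega_\pi=\Delta\cap\pi$. Any two points lie in a vertical plane, so $\Omega=\Delta$.

If $\Omega=\R^3$, all limit lines in Step 2 are at infinity. Then the line at infinity of every vertical plane belongs to the complex, which means that $f(dt,dt)$ has no quadratic terms in $\p$. Having no zeros, it is constant. The bound on the speed now makes the polynomial $f$ bounded, hence constant. This proves (1).

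\smallskip
{\it Step 4: necessity in} (2). A bounded cell of at most four planes is a tetrahedron. Take homogeneous coordinates in which its faces are $p^i=0$, $i=1,\dots,4$, and let $Q(p^{ij})=0$ be the equation of the complex in Pl\"ucker coordinates. Isotropy of the $i$th face means that every monomial of $Q$ contains the index $i$. Hence
$$
Q=b_1p^{41}p^{23}+b_2p^{42}p^{31}+b_3p^{43}p^{12}.
$$
This is a tetrahedral complex, and the $b_i$ are distinct because $\det f\not\equiv0$. Linear transformations of the dependent and independent variables act projectively on $\p$ and respect the correspondence between equations and complexes \cite{BFT, FM}. So the equation is equivalent to (I).

\smallskip
{\it Step 5: sufficiency in} (2). Adding a linear function to $u$, we may assume that $\Omega$ contains a ball of radius $r_0$ about $0$.

First let the data be compactly supported. As a surface in $\R^4$ with a field of hyperplanes, they satisfy (a)--(c) of Sect.~2.2 for equation (I). Sect.~4.2 gives a properly embedded solution hypersurface containing them, at bounded distance from the hyperplane $u=0$. Its tangent hyperplanes are nondegenerate, so by connectedness they lie in $\Omega$. Its projection to $(t,x,y)$ is therefore a proper local diffeomorphism, and it is the graph of a global solution.

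For general data $u|_{t=0}=u_0$, $u_t|_{t=0}=u_1$, we may assume $u_0(0)=0$. Then $|u_0|\leq Cr$, where $r^2=x^2+y^2$. Given $R$, we replace the data by $(\chi u_0,\chi u_1)$, where $\chi(r)$ is nonincreasing, equals $1$ for $r\leq R$, and has compact support. This changes $\p$ into $\chi\p+O(r|\chi'|)$.

On $[R,2R]$ let $\chi$ decrease to $1-\delta$, with $\delta$ so small that the new data stay in $\Omega$. For $r\geq2R$, by convexity, $\chi\p$ is at distance at least $\delta r_0$ from the complement of $\Omega$. Since $\int dr/r=\infty$, we can let $\chi$ decrease to zero with $r|\chi'|$ as small as we wish. So the truncated data lie in $\Omega$.

As $R\to\infty$, the corresponding solutions agree on an exhausting family of double cones. They define the required global solution. This finishes the proof of Theorem 3.

\medskip

\noindent{\bf Example 1.} Take the complex $p^{13}p^{24}+p^{14}p^{23}=0$ in the coordinates $x^1,\dots,x^4$, and put
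$$
t=x^1+x^2+x^3+x^4,\quad u=x^1+x^2-x^3-x^4,\quad x=x^1-x^2,\quad y=x^3-x^4.
$$
The symbol of the associated equation, evaluated on $\tau dt+k\,dx+l\,dy$, is
$$
4\tau^2+(u_xl-u_yk)^2-\big(u_x\tau-(1+u_t)k\big)^2-\big(u_y\tau+(1-u_t)l\big)^2.
$$
This is equation (\ref{ex}), and $\Omega=\{|u_x|<1-u_t,\ |u_y|<1+u_t\}$ is a tetrahedron of the complex. The four covectors $dx^i$ are null. They are future directed at $\p=0$, and hence throughout $\Omega$. So $dt+c_1dx+c_2dy$ is timelike for $|c_1|,|c_2|<1$, and Theorem 3 applies.

\medskip

\noindent{\bf Example 2.} The singular surface of a generic complex is an irreducible quartic, and that of the equation for timelike minimal surfaces is a double quadric \cite{FM}. Neither contains a plane. These equations therefore have no domain of global regularity.

\medskip

\noindent{\bf Remark.} Theorem 3 does not decide which of the unbounded polyhedra in part (1) are domains of global regularity. Theorem 1 concerns the real forms (I)--(V). Real forms for which $D$ has complex zeros are not treated here.

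\end{document}
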